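# Almost all Shimura varieties are of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible arithmetic quotient of a bounded symmetric domain of sufficiently large dimension is of general type. We also prove that, over all dimensions and all types of domain, only finitely many irreducible congruence quotients are not of general type. The groups may have torsion and the quotients may be compact or not.

## 1. Introduction

Let $D$ be a bounded symmetric domain of dimension $n$, let $G=\operatorname{Aut}(D)$, and let $\Gamma\subset G$ be an irreducible arithmetic lattice. The words *irreducible* and *congruence* refer to $\Gamma\cap G^0$. We say that $X=\Gamma\backslash D$ is of general type if a smooth projective model is. Cusps, branch divisors and quotient singularities can each prevent this.

The known results treat one family at a time.

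* $\mathcal A_g$ is of general type for $g\ge7$ (Tai [Ta], Freitag, Mumford).
* There are only finitely many exceptions among Hilbert modular groups (Tsuyumine [Ts]), finite index subgroups of $\mathrm{Sp}_4(\mathbb Z)$ (Borisov [Bo]), and congruence Fuchsian groups (Thompson, Long–Maclachlan–Reid; see [FR]).
* Gritsenko, Hulek and Sankaran [GHS] treated two series of lattices of signature $(2,n)$. Ma [Ma] proved general type for all such lattices when $n\ge108$, and finiteness of the exceptions when $n\ge21$ or $n=17$. For stable orthogonal groups he proved finiteness when $n\ge 9$.
* Horinaga, Maeda and Yamauchi [HMY] proved finiteness for ball quotients of even dimension $n>12$ over imaginary quadratic fields of odd discriminant less than $-3$. Horinaga and Maeda [HM1, HM2] treated further unitary, symplectic, quaternionic and orthogonal families over $\mathbb Q$.

We prove the general statement.

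**Theorem 1.**

(a) *There is an absolute constant $n_0$ such that $\Gamma\backslash D$ is of general type whenever $\dim D\ge n_0$ and $\Gamma$ is an irreducible arithmetic lattice.*

(b) *Up to isomorphism there are only finitely many pairs $(D,\Gamma)$, with $\Gamma$ an irreducible congruence lattice, such that $\Gamma\backslash D$ is not of general type.*

Products with the $j$-line show that irreducibility is needed. Noncongruence curves of genus zero show that (b) needs the congruence hypothesis.

In fact the obstructions are asymptotically negligible. Let $Y$ be a smooth projective variety with a birational morphism to the Baily–Borel compactification $X^*$. Let $L$ be the pullback to $Y$ of the ample $\mathbb Q$-line bundle on $X^*$ induced by $K_D$. Then $L=K_Y+\Delta$ for a natural $\mathbb Q$-divisor $\Delta$, described in §2. Write $\Delta^+$ for its positive part. For an integer $b\ge1$, consider the property

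$$(P_b)\qquad L-b\Delta^+\ \text{ is pseudo-effective on every such }Y.$$

It implies that $K_Y-(1-1/b)L$ is pseudo-effective. Since $L$ is big, $(P_2)$ implies general type, and Theorem 1 follows from the next result.

**Theorem 2.** *Fix $b$.*

(a) *Property $(P_b)$ holds for all irreducible arithmetic lattices when $n\ge n_0(b)$.*

(b) *It holds for all but finitely many irreducible congruence pairs $(D,\Gamma)$.*

Section 9 deduces that Ma's finiteness theorem holds for all $n\ge3$, and that his finiteness theorem for reflective modular forms holds for every type of domain. We do not compute $n_0$, and the finite set in (b) is not effective.

**Method.** We use no liftings and no explicit covolume formulas.

For fixed $D$, the main observation is that a product of cusp forms of weights 2 and 3 automatically vanishes on $\frac12\Delta^+$. Diskant's inequality amplifies this vanishing. We then apply the Benjamini–Schramm convergence theorem of Frączyk, Hurtado and Raimbault [FHR], which is used only for part (b).

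For $n\to\infty$, we show that nearby cusp monodromies commute, as do suitable powers of nearby elliptic monodromies of large order. The remaining monodromies resemble reflections and can be counted.

Several ideas come from earlier work. The age estimate is that of Reid and Tai. Plurisubharmonic functions near cusps were used by Bakker and Tsimerman [BT]. The obstruction count in §6 extends [GHS, Proposition 4.1]. The use of the height gap follows Frączyk–Hurtado–Raimbault. Section 8 adapts the polynomial method for few-distance sets and the expansion argument of Kazhdan and Margulis.

## 2. Divisors and monodromy

### Arithmetic data

Regard $G$ as a subgroup of $\operatorname{Aut}(\mathfrak g)$, where $\mathfrak g=\operatorname{Lie}G$. Give $D$ the metric defined by the Killing form $B$.

There are a totally real field $F$ of degree $d$ and an absolutely simple Lie algebra $\mathfrak g_F$ such that $\mathfrak g=\bigoplus_\sigma\mathfrak g_F\otimes_\sigma\mathbb R$. The sum is over $s$ real places, called noncompact, and $D=\prod D_\sigma$ accordingly. At the other places $\mathfrak g_F$ is compact. Put $\rho=d/s$. Let $h$ be the dual Coxeter number of $\mathfrak g_F$. The absolute rank is less than $h$, and $n\le sh^2$.

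The group $\Gamma$ acts semilinearly on $\mathfrak g_F\subset\mathfrak g$ and preserves an $\mathcal O_F$-lattice in it. Indeed, a small normal subgroup of finite index spans $\operatorname{End}_F(\mathfrak g_F)$ over $\mathbb Q$, and this algebra meets $\operatorname{ad}\mathfrak g$ in $\operatorname{ad}\mathfrak g_F$. If $X$ is noncompact, then $\rho=1$. If $X$ is compact, then $\Gamma$ has no nontrivial unipotent elements.

A modular form of *weight $k$* is a $\Gamma$-invariant holomorphic section of $K_D^k$, holomorphic at the cusps. Let $\mathcal C_k$ be the space of cusp forms. The Chern form $\omega$ of $K_D$ is $1/4\pi$ times the Kähler form. By [Mu], $L^n=\int_X\omega^n$, and for sufficiently divisible $k$,

$$\dim\mathcal C_k=(k/4\pi)^n\operatorname{vol}X+o(k^n).\tag{1}$$

### Local structure

Let $E\subset Y$ be a prime divisor. Take coordinates $(t,w)$ at a general point of $E$, with $E=\{t=0\}$, and put $t=e^{2\pi i\tau}$. The map from $\{t\ne0\}$ to $X$ lifts to a map $\phi(\tau,w)$ into $D$, and $\phi(\tau+1,w)=\gamma\phi(\tau,w)$ for some $\gamma\in\Gamma$.

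Choose $l\geq 1$ such that $\gamma^l$ lies in a neat normal subgroup of finite index. The toroidal charts for that subgroup [AMRT, Chapter III] give

$$\phi(\tau,w)=\exp(\tau N)\,\Psi(t^{1/l},w),\qquad\gamma^l=\exp(lN).$$

Here $\Psi$ is holomorphic at the origin, with values in the compact dual of $D$. There are two possibilities.

* $N=0$ and $\Psi$ takes values in $D$.
* $N$ is a rational point of the open cone in the centre $U$ of the unipotent radical attached to a rational boundary component, and $\Psi$ takes values in $U_{\mathbb C}D$.

In both cases $\exp(iyN)\Psi(0,0)\in D$ for large $y$.

Let $\Omega$ be a holomorphic volume form on $D$ in the first case, and a $U_{\mathbb C}$-invariant one on $U_{\mathbb C}D$ in the second. It generates the log canonical bundle of the toroidal chart, which is the pullback of $L$ [Mu].

Let $\alpha_E\ge0$ be the order in $t$ of $\phi^*\Omega/(d\tau\wedge dw)$. For a nonzero form $f$ of weight $k$, let $\nu_E(f)\ge0$ be the order in $t$ of $\phi^*(f/\Omega^k)$. As a rational $k$-canonical form on $Y$, $f$ has order $\nu_E(f)+k(\alpha_E-1)$ along $E$. Hence

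$$\Delta=\sum_E(1-\alpha_E)E,\qquad kL\sim_{\mathbb Q}\sum_E\nu_E(f)E.\tag{2}$$

If $N=0$ then $\alpha_E>0$. If $N\ne0$ then $\nu_E(f)>0$ for cusp forms. Since orders on $Y$ are integers,

$$\nu_E(f)+k\alpha_E\in\mathbb Z_{\ge1}\qquad(0\ne f\in\mathcal C_k).\tag{3}$$

An element of $G$ of finite order has eigenvalues $e^{2\pi ia_j}$, with $0\le a_j<1$, on the tangent space at a fixed point. We call the $a_j$ its *angles* and their sum its *age*.

**Lemma 3.** *The element $\gamma_0=\gamma\exp(-N)$ has finite order, commutes with $N$, and has age at most $\alpha_E$. If $N=0$ and $\alpha_E<1$, then $\gamma\ne1$ and*
$$\nu_E(f)\ge a_{\min}\operatorname{ord}_{D^\gamma}f,$$
*where $D^\gamma$ is the fixed locus and $a_{\min}$ is the least nonzero angle.*

*Proof.* Since $\gamma$ commutes with $\exp(lN)$, it fixes $N$, and $\gamma_0^l=1$. Moreover $\Psi(e^{2\pi i/l}z,w)=\gamma_0\Psi(z,w)$.

Linearize $\gamma_0$ at $\Psi(0,0)$. Its eigenvalues there equal those at the fixed point $\exp(iyN)\Psi(0,0)\in D$. By equivariance, the $j$-th components of $\Psi$, of $N(\Psi)+\partial_\tau\Psi$ and of each $\partial_{w_i}\Psi$ are divisible by $t^{a_j}$. Taking the determinant gives $\alpha_E\ge\sum a_j$.

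If $\gamma=1$, then $\alpha_E$ is a positive integer. If $N=0$, the coordinates with $a_j\neq0$ define $D^\gamma$, which gives the last inequality. ∎

## 3. A fixed domain

Call $x\in D$ *$R$-thick* if $\operatorname{dist}(x,\gamma x)\ge R$ for all $\gamma\in\Gamma\setminus\{1\}$.

**Theorem 4.** *Given $D$ and $b$, there are $R,\epsilon>0$ such that $(P_b)$ holds whenever the $R$-thick points make up a proportion at least $1-\epsilon$ of the volume of $X$.*

*Proof.* Let $f_2\in\mathcal C_2$ and $f_3\in\mathcal C_3$ be nonzero. Suppose that $\alpha_E$ lies in $[0,\frac13]$, $(\frac13,\frac12]$, $(\frac12,\frac23]$ or $(\frac23,1)$. By (3), the integer $\nu_E(f_2)+\nu_E(f_3)+5\alpha_E$ is at least $2$, $3$, $4$ or $5$ respectively. In every case

$$\nu_E(f_2)+\nu_E(f_3)\ge\tfrac12(1-\alpha_E).\tag{4}$$

For $k\ge2$, the Bergman kernel $\mathcal K_k(z,w)$ of $K_D^k$ is integrable in $z$, and its Poincaré series is the reproducing kernel of $\mathcal C_k$ [Ea]. Let $x$ be $R$-thick, and let $z,w$ be within distance 1 of $x$. The unit balls about the points $\gamma z$ are disjoint. By the mean value inequality, the terms with $\gamma\ne1$ have total norm at most

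$$C_D\int_{\operatorname{dist}(y,w)\ge R-3}\|\mathcal K_k(y,w)\|\,dy.$$

For $k=2,3$ this tends to zero as $R\to\infty$, uniformly in $\Gamma$. By Cauchy's estimates, the Fubini–Study form defined by an orthonormal basis of $\mathcal C_k$ is uniformly close to $k\omega$ at $R$-thick points.

We may replace $Y$ by a higher model, since pseudo-effectivity is preserved by pushforward. So assume that the moving parts of $\mathcal C_2$ and $\mathcal C_3$ are base point free, and let $M$ be their sum. By (2) and (4), $5L-M-\frac12\Delta^+$ is $\mathbb Q$-effective. Fubini–Study forms are semipositive. Hence, for any prescribed $\delta>0$ and suitable $R,\epsilon$,

$$1-\delta\le v:=\frac{M^n}{(5L)^n}\le a:=\frac{M^{n-1}\cdot5L}{(5L)^n}\le1.$$

Let $r$ be the largest number such that $M-5rL$ is pseudo-effective. For $n\ge2$, Diskant's inequality for nef and big classes [BFJ, Theorem F] reads

$$\big(a^{1/(n-1)}-r\big)^n\le a^{n/(n-1)}-v.$$

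Thus $r\ge1-\delta-\delta^{1/n}$. For $n=1$ we have $r=v$. Finally, $10(1-r)L-\Delta^+$ is pseudo-effective, so it suffices to take $\delta$ small. ∎

**Corollary 5.** *For fixed $D$ and $b$, property $(P_b)$ fails for only finitely many conjugacy classes of irreducible congruence lattices.*

*Proof.* Take pairwise nonconjugate such lattices $\Gamma_i$. A lattice has finite index in its normalizer, so after passing to a subsequence the groups $\Gamma_i^0=\Gamma_i\cap G^0$ are pairwise nonconjugate. By [FHR, Theorem A], for each $R$ the proportion of $R$-thick points for $\Gamma_i^0$ tends to 1. Equivalently, random $G^0$-conjugates of $\Gamma_i^0$ converge in law to the trivial subgroup in the Chabauty topology.

Any limit of the random $G^0$-conjugates of $\Gamma_i$ therefore meets $G^0$ trivially, and has order at most $[G:G^0]$. Its expected counting measure is a finite measure on $G$, invariant under conjugation by $G^0$. Unipotent one-parameter groups have polynomial orbits in $\operatorname{End}(\mathfrak g)$. By Poincaré recurrence, the measure is thus supported on the centralizer of $G^0$, which is trivial. So the limit is trivial, and Theorem 4 applies to $\Gamma_i$ for large $i$. ∎

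It remains to prove Theorem 2(a).

## 4. Preparations for large dimension

### Elements of age less than one

**Lemma 6.** *Let $n\ge7$. Let $g\in G$ preserve $\mathfrak g_F$ and have finite order and age less than 1.*

1. *The element $g$ is $F$-linear.*
2. *For every $q$, each coset of the group of $q$-th roots of unity contains at most $18q^{3/4}$ distinct eigenvalues of $g$ on $\mathfrak g$.*
3. *Each eigenvalue has order at most $C_0\rho^5$, where $C_0$ is absolute.*

*Proof.* (1) Otherwise $g$ permutes the factors of $D$ without fixing any, so its trace on the tangent space is zero. Then $n=\sum(1-\cos2\pi a_j)\le2\pi\sum a_j<7$.

(2) Put $A=\{0,a_1,\dots,a_n\}$. Since $\mathfrak g_{\mathbb C}=\mathfrak p^+\oplus[\mathfrak p^+,\mathfrak p^-]\oplus\mathfrak p^-$, all eigenvalues lie in $e^{2\pi i(A-A)}$.

At most $q^{1/2}$ angles exceed $q^{-1/2}$, so $A$ is covered by at most $3q^{1/2}$ intervals of length $1/q$. At most $q^{1/4}$ angles exceed $q^{-1/4}$, so $A-A$ is covered by $[-q^{-1/4},q^{-1/4}]$ and at most $2q^{1/4}$ translates of $\pm A$. This gives at most $9q^{3/4}$ intervals of length $1/q$. Each contains at most two points of a coset of $q^{-1}\mathbb Z$.

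(3) Let $\zeta$ be an eigenvalue of order $q$ at the place $\sigma$. For $\tau\in\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$, the number $\tau\zeta$ is an eigenvalue at $\tau\sigma$. This place is noncompact for a proportion $1/\rho$ of all $\tau$. Hence $\varphi(q)/\rho\le18q^{3/4}$. Now use $\varphi(q)\gg q^{19/20}$. ∎

Fix $b$, and a large constant $q_0=q_0(b)$ to be chosen in §7. The finitely many divisors with $\alpha_E<1$ fall into three classes:

* **I:** $N\ne0$.
* **II:** $N=0$ and the order of $\gamma$ is divisible by a prime power $q\ge q_0$.
* **III:** all the others. Here $N=0$ and $\gamma^m=1$, with $m=q_0!$.

Let $\Delta_{\rm I},\Delta_{\rm II},\Delta_{\rm III}$ be the reduced sums of these divisors. Their total is at least $\Delta^+$. It therefore suffices to prove that, for large $n$,

$$L-3b\Delta_{\rm I},\quad L-3b\Delta_{\rm II},\quad L-3b\Delta_{\rm III}\quad\text{are pseudo-effective.}\tag{5}$$

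### Formulas on $D$

For $o\in D$, let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, with involution $\theta\in G$. Put $|\xi|_o^2=-B(\xi,\theta\xi)$. Let $Z_o\in\mathfrak k$ be the element inducing the complex structure $J$ on $\mathfrak p$, so $|Z_o|_o^2=2n$.

We use the polydisc and Peirce decompositions [AMRT, Chapter III; Sa]. There are commuting $\mathfrak{sl}_2$-triples $(e_j,u_j,e_j')$, attached to long roots, with
$$\theta e_j=-e_j',\qquad B(u_j,u_j)=4h,\qquad B(e_j,e_j')=2h.$$
They are centralized by $Z_o-\frac12\sum(e_j-e'_j)$. Every $w\in\mathfrak p$ is conjugate under the stabilizer of $o$ to some $\sum t_ju_j$.

Put $t_0=0$. There is a complex orthogonal decomposition $\mathfrak p=\bigoplus_{0\le i\le j}\mathfrak p_{ij}$, with $\mathfrak p_{00}=0$. On $\mathfrak p_{ij}$, the operator $(\operatorname{ad}w)^2$ acts by $(t_i+t_j)^2$ and $(t_i-t_j)^2$ on two real halves exchanged by $J$. Also

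$$\|\operatorname{ad}w\|\le|w|/\sqrt h,\qquad\operatorname{tr}\big((\operatorname{ad}w)^2|_{\mathfrak p}\big)=|w|^2/2.\tag{6}$$

## 5. Cusps: class I

In this section $X$ is noncompact, so $s=d$.

Call $\xi\in\mathfrak g$ *positive* if it is $G$-conjugate to a nonempty sum of distinct $e_j$. The elements of the cones of boundary components are positive. A positive element satisfies $(\operatorname{ad}\xi)^3=0$, and $\exp(iy\xi)D\subset D$ for $y\ge0$.

Put $H_\xi(x)=-B(Z_x,\xi)$. This is the divergence of the vector field $-J\xi$ with respect to the invariant volume form $\mu$. Indeed, the $\mathfrak p$-part of $\xi$ contributes zero at $x$ by symmetry, and the $\mathfrak k$-part acts linearly.

For positive $\xi,\eta$ we have

$$H_\xi(x)\ge\sqrt{h/2}\,|\xi|_x,\qquad B(\xi,\eta)\le0.\tag{7}$$

For $\xi=e_j$, the first statement is an equality at $o$, hence everywhere by the Iwasawa decomposition. The triangle inequality gives the general case. The second statement follows from the first, because $e_j=\lim_{t\to\infty}2e^{-2t}Z_{\exp(tu_j)o}$.

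Let $\mathcal N$ be the set of positive $\xi$ with $\exp\xi\in\Gamma$. Put $T_0=d\sqrt{h/8}$, so that $T_0\ge n^{1/4}/3$.

**Lemma 7.** *If $\xi,\eta\in\mathcal N$ satisfy $H_\xi(x)<T_0$ and $H_\eta(x)<T_0$, then $[\xi,\eta]=0$.*

*Proof.* Since $(\operatorname{ad}\xi)^3=0$, the operator $2\operatorname{ad}\xi$ is an integral polynomial in $\exp\xi$. Hence $4B_F(\xi,\eta)\in\mathcal O_F$, where $B_F$ is the Killing form over $F$. If this number were nonzero, the arithmetic–geometric mean inequality, (7) on each factor, and Cauchy–Schwarz would give

$$d\le2\sum_\sigma\big(|\xi_\sigma|_x|\eta_\sigma|_x\big)^{1/2}\le\big(8H_\xi(x)H_\eta(x)/h\big)^{1/2}<d.$$

So $B(\xi,\eta)=0$. By (7), the function $g\mapsto B(g\xi,\eta)$ is maximal at $g=1$. Differentiating gives $[\xi,\eta]=0$. ∎

Set $T=T_0/2$. For commuting $\xi_1,\dots,\xi_k\in\mathcal N$ and $y\in\mathbb R_{\ge0}^k$, put $g_y=\exp(-i\sum y_j\xi_j)$. The set of $y$ with $g_yx\in D$ is stable under decreasing coordinates. On it define

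$$\Phi(x,y)=\log\frac{g_y^*\mu}{\mu}(x)-T\sum y_j.$$

Let $\psi(x)\le0$ be the infimum over all commuting families and all such $y$. This function is $\Gamma$-invariant.

**Lemma 8.** *The function $\psi$ is finite. The logarithm of the density of $e^\psi\mu$ in holomorphic coordinates is plurisubharmonic.*

*Proof.* We have $\partial\Phi/\partial y_j=H_{\xi_j}(g_yx)-T$. Use the Cartan decomposition at $g_yx$. Since commuting nilpotent elements are $B$-orthogonal, (7) gives

$$\frac{\partial}{\partial y_i}H_{\xi_j}(g_yx)=B(\xi_{i,\mathfrak p},\xi_{j,\mathfrak p})=-\tfrac12B(\xi_i,\theta\xi_j)\ge0.$$

Thus $\Phi$ increases with $y_j$ whenever $H_{\xi_j}(x)>T$, and such $\xi_j$ may be omitted from the infimum. It follows that, near any $x_0$, the infimum can be computed with the single family
$$\{\xi\in\mathcal N:H_\xi(x_0)<T_0\}.$$
This family is finite by (7), and commutes by Lemma 7.

For $i=j$, the derivative above equals $|\xi_j|^2/2\ge H_{\xi_j}^2/4n$. This forces $y_j\le4n/H_{\xi_j}(x)$. Since $g_y^*\mu\ge\mu$, the function $\psi$ is finite.

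Now consider
$$\{(x,\zeta)\in D\times\mathbb C^k:\ \operatorname{Im}\zeta_j>0,\ \exp(-\textstyle\sum\zeta_j\xi_j)x\in D\}.$$
This open set is pseudoconvex, being isomorphic to a closed submanifold of $D\times D\times\mathbb H^k$. Its fibres over $D$ are connected tubes. The log density of $\exp(-\sum\zeta_j\xi_j)^*\mu$, minus $T\sum\operatorname{Im}\zeta_j$, is plurisubharmonic in $(x,\zeta)$ and independent of $\operatorname{Re}\zeta$. Kiselman's minimum principle [Ki] says that its infimum over $\zeta$ is plurisubharmonic. ∎

Let $E$ be of class I. By Lemmas 3 and 6, $\gamma_0^{m_0}=1$ for an absolute constant $m_0$. Hence $m_0N\in\mathcal N$.

Put $y=\operatorname{Im}\tau$ and fix a large $y_0$. For $0\le\operatorname{Re}\tau\le1$, small $w$ and large $y$, the points $\exp(-i(y-y_0)N)\phi(\tau,w)$ remain in a compact subset of $D$. Use this translation in the definition of $\psi$. As it preserves $\Omega$, we obtain

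$$\phi^*(e^\psi\mu)\le\text{const}\cdot e^{-Ty/m_0}|\phi^*\Omega|^2=\text{const}\cdot|t|^{2T/(4\pi m_0)}|\phi^*\Omega|^2.$$

Along every other divisor, $\phi^*(e^\psi\mu)\le\phi^*\mu\le\text{const}\cdot|\phi^*\Omega|^2$.

So $e^\psi\mu$ defines a metric on $L-\frac{T}{4\pi m_0}\Delta_{\rm I}$ over a Zariski open set, whose plurisubharmonic weights are locally bounded above outside codimension two. These weights extend to $Y$, and the class is pseudo-effective. Since $T\to\infty$ with $n$, this proves (5) for class I.

## 6. Forms vanishing along fixed loci

Let $1\ne\gamma\in\Gamma$ have finite order, and let $S=D^\gamma$ have codimension $c$. The stabilizer $\Gamma_S$ is commensurable with an arithmetic subgroup of the centralizer of $\gamma$, and acts on $S$ with finite covolume. For $o\in S$, write $\mathfrak p=\mathfrak p'\oplus\mathfrak n$ for the tangent and normal spaces.

Put $W_o(x)=J(Z_x)_{\mathfrak p}$. If $x=\exp(\sum t_ju_j)o$, then $W_o(x)=\sum\frac12\sinh(2t_j)u_j$. Thus $W_o:D\to\mathfrak p$ is a bijection.

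Say that $x$ lies in the *$\lambda$-tube of $S$, with foot $o$*, if
$$W_o(x)\in\mathfrak n,\qquad|W_o(x)|\le\lambda\sqrt h.$$
The first condition says that $o$ is a critical point of $o\mapsto-B(Z_x,Z_o)$ on $S$. In the direction $\sum v_ju_j$, the second derivative of this function is $2\sum v_j^2(H_{e_j}+H_{\theta e_j})(x)>0$, by (7). So the function is strictly convex and the foot is unique.

For $x$ in the tube, the norms $|\cdot|_x$ and $|\cdot|_o$ differ by a factor at most $1+2\lambda$. We have

$$\operatorname{dist}(x,o)\le\lambda\sqrt h,\qquad\|\gamma^j\|_x\le(1+2\lambda)^2\quad(j\in\mathbb Z),\tag{8}$$

where $\|\cdot\|_x$ is the operator norm on $\mathfrak g$.

**Proposition 9.** *Let $\mathcal S$ be a finite union of $\Gamma$-orbits of such loci. Choose, equivariantly, measurable subsets $S^\circ\subset S$ having at least half the volume modulo $\Gamma_S$. Suppose that each $x\in D$ lies in the $\lambda$-tube, with foot in $S^\circ$, of at most $M\geq 1$ members of $\mathcal S$. Let $\beta$ be a positive integer such that*

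$$2M<\left(\frac{1+\min(\lambda,\lambda^2)/9}{1+4\beta/h}\right)^{h/2}.\tag{9}$$

*Then some nonzero modular form, of weight $k>0$, vanishes to order at least $\beta k$ along every $S\in\mathcal S$.*

*Proof.* For $w\in\mathfrak p$, let $Q_w=(\operatorname{ad}w)^2+(\operatorname{ad}Jw)^2$ on $\mathfrak p$. For $w=\sum t_ju_j$, this acts on $\mathfrak p_{ij}$ by $2(t_i^2+t_j^2)$. It is Hermitian and semipositive, with norm at most $|w|^2/h$ and complex trace $|w|^2/2$.

A prime will denote compression to $\mathfrak p'$, and determinants are complex unless stated otherwise. Put

$$I_S(T)=\int_{w\in\mathfrak n,\ |w|^2\le T}\det(1+Q_w')\,dw.$$

Choose a neat normal subgroup $\Gamma_1\subset\Gamma_S$ of finite index, and put $v_S=\operatorname{vol}(\Gamma_1\backslash S)/[\Gamma_S:\Gamma_1]$.

*Step 1. Vanishing along $S$ imposes at most $(k/4\pi)^nv_SI_S(4\beta)+o(k^n)$ conditions on $\mathcal C_k$.*

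Filter $\mathcal C_k$ by order of vanishing. The $j$-th quotient embeds in the $\Gamma_S$-invariant holomorphic sections of $K_D^k\otimes\operatorname{Sym}^j\mathfrak n^*$ on $S$. These Taylor coefficients are bounded, by Cauchy's estimates. They therefore extend to sections of Mumford's canonical extensions on a smooth toroidal compactification of $\Gamma_1\backslash S$ [Mu].

The quotients with $j<\beta k$ thus embed in the invariant sections of $\mathcal L^k$. Here $\mathcal L=K_D\otimes\mathcal O(\beta)$ on the $n$-dimensional bundle of lines in $\mathfrak n\oplus\mathcal O$.

The Chern curvature of $\mathfrak n^*$ in a unit direction $w$ is $\omega(2Q'_w\,\cdot,\cdot)$. This is the usual formula for bisectional curvature; the constant is fixed by the fact that $\sum 2Q_w=1$ over a unitary basis of $\mathfrak p$. So the metric on $\mathcal L$ is semipositive. It has logarithmic growth, hence zero Lelong numbers, and $\mathcal L$ is nef [De].

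By [Mu], $\mathcal L^n$ is the integral of the top power of the Chern form. On a fibre, the radial variable $r=\beta|w|^2/(1+|w|^2)$ carries the measure $r^{c-1}dr/(c-1)!$ on $[0,\beta]$. Integration along the fibres gives

$$\frac{\mathcal L^n}{n!}=(4\pi)^{c-n}\operatorname{vol}(\Gamma_1\backslash S)\,(2\pi)^{-c}I_S(2\beta)\le(4\pi)^{-n}\operatorname{vol}(\Gamma_1\backslash S)\,I_S(4\beta).$$

The group $\Gamma_S/\Gamma_1$ acts faithfully on the function field of this projective bundle. Choose a basis of that field over the invariant subfield. Multiplication by this basis embeds $[\Gamma_S:\Gamma_1]$ copies of the invariant sections into $H^0(\mathcal L^k\otimes\mathcal A)$, for a fixed line bundle $\mathcal A$. Asymptotic Riemann–Roch now proves the claim.

*Step 2. Put $\kappa=\sqrt{1+\lambda^2}$ and $T=\lambda^2h/2\kappa$. The part of the tube over $S^\circ$ has volume at least $\frac12v_SI_S(T)$ modulo $\Gamma_S$.*

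Let $x=\exp(w)o$ with $w=\sum t_ju_j$, and let $W=W_o(x)$. The element $(Z_x)_{\mathfrak k}$ acts on $\mathfrak p$ as $JA$, where
$$A|_{\mathfrak p_{ij}}=\tfrac12(\cosh2t_i+\cosh2t_j)=\cosh(t_i+t_j)\cosh(t_i-t_j).$$
The real Jacobian of $W_o$ at $x$ is $\det_{\mathbb R}(\cosh\operatorname{ad}w|_{\mathfrak p})=\det A$. Moving $x$ by $\exp v$, with $v\in\mathfrak p'$, changes $W_o(x)$ by $Av$ to first order. So in the coordinates (foot, $W$), the volume density is $(\det A')^2/\det A$.

In the tube we have $\cosh 2t_j\le\kappa$, and hence
$$1+Q_W/2\kappa\le A\le\kappa.$$
Fischer's determinant inequality gives $\det A\le\kappa^c\det A'$. The density is therefore at least $\kappa^{-c}\det(1+Q'_W/2\kappa)$. Rescaling $W$ by $\sqrt{2\kappa}$ proves the claim.

*Step 3. $I_S(T)>2M\,I_S(4\beta)$.*

Put $\Theta=(h+T/3)/(h+4\beta)$. By (9), $\Theta^{h/2}>2M$, and in particular $T/3>4\beta$. For a unit vector $w\in\mathfrak n$, put $P(r)=r^c\det(1+rQ'_w)$.

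The eigenvalues of $Q'_w$ lie in $[0,1/h]$ and have sum at least $1/2-c/h$. The function $z\mapsto\log\frac{1+Tz/3}{1+4\beta z}$ is concave, so it is at least $hz\log\Theta$ on $[0,1/h]$. Since also $T/12\beta\ge\Theta$, we get $P(T/3)\ge\Theta^{h/2}P(4\beta)$. Moreover,
$$\int_0^TP(r)\frac{dr}r\ge P(T/3),\qquad\int_0^{4\beta}P(r)\frac{dr}r\le P(4\beta).$$
Integration over $w$ proves the claim.

Step 2 and the multiplicity hypothesis give $\sum_{S\in\Gamma\backslash\mathcal S}v_SI_S(T)\le2M\operatorname{vol}X$. By Step 3, $\sum v_SI_S(4\beta)<\operatorname{vol}X$. Step 1 and (1) finish the proof. ∎

## 7. Large order: class II

Let $\gamma$ be conjugate in $\Gamma$ to the monodromy of a divisor of class II. Let $q\ge q_0$ be a power of a prime $\ell$ that exactly divides the order of $\gamma$. Put $\gamma_*=\gamma^{\operatorname{ord}(\gamma)/\ell}$, an element of order $\ell$.

By Lemma 6, $q\le C_0\rho^5$. Thus taking $q_0$ large forces $\rho$ to be large. Set $\lambda=e^{\rho/10}$.

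**Lemma 10.** *If $q_0$ is large, any two such elements $\gamma_*,\gamma_*'$ whose fixed loci have intersecting $\lambda$-tubes commute.*

*Proof.* Work in $\mathfrak g_F\otimes_\sigma\bar{\mathbb Q}$, with $\sigma$ noncompact. We first show that a spectral projector $P$ of $\gamma_*$ is almost integral. It is integral at all primes not above $\ell$.

At a prime above $\ell$, split the lattice using the spectral projectors of the prime-to-$\ell$ part of $\gamma$. On one summand, the eigenvalues of $\gamma$ lie in a single coset of the $q$-th roots of unity. By Lemma 6 there are at most $k=\lfloor18q^{3/4}\rfloor$ of them. Let $\zeta$ be one, and put $\varpi=1-e^{2\pi i/q}$.

The operator $y=(\gamma-\zeta)/\varpi$ has integral eigenvalues. Two eigenvalues of $\gamma$ that give different eigenvalues of $\gamma_*$ have a ratio of order exactly $q$. The corresponding eigenvalues of $y$ therefore differ by a unit. So on this summand $P$ is an integral polynomial in $y$ of degree less than $k$, and $\varpi^kP$ is integral.

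It follows that $\ell^{k/\varphi(q)}P$ is integral at every prime. For large $q_0$ we have $\ell^{k/\varphi(q)}\le1.1$.

Let $P'$ be a spectral projector of $\gamma'_*$, and suppose that $[P,P']\ne0$. At a compact place, $P$ and $P'$ are orthogonal projectors. Their commutator is skew-Hermitian of norm at most $1/2$, and in particular has a nonzero eigenvalue $z$. At a noncompact place, (8) at a common point of the tubes bounds the norm of the commutator by $2(3\lambda)^4$. The product formula for $z$ gives

$$1\le1.1^2\,(1/2)^{1-1/\rho}\big(2(3\lambda)^4\big)^{1/\rho}=0.605\,e^{0.4}\,324^{1/\rho}.$$

Since $0.605\,e^{0.4}<0.91$, this fails for large $\rho$. So all the spectral projectors commute. ∎

An elementary abelian $\ell$-subgroup of $\operatorname{Aut}(\mathfrak g_F\otimes_\sigma\mathbb C)$ preserves a Cartan subalgebra [BM]. The kernel of its action on that subalgebra lies in a maximal torus, and the image is diagonalizable. So its order is at most $\ell^{2h}$.

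Apply Proposition 9 to the $\Gamma$-orbits of the loci $D^{\gamma_*}$, with
$$S^\circ=S,\qquad M=(C_0\rho^5)^{2h+1},\qquad\beta=\lceil3bC_0\rho^5\rceil.$$
The right side of (9) is at least $(e^{\rho/10}/45\beta)^{h/2}$. So (9) holds, uniformly in $h$, once $\rho$ is large in terms of $b$. Fix $q_0$ accordingly.

Since $D^\gamma\subset D^{\gamma_*}$, Lemmas 3 and 6 show that the resulting form satisfies $\nu_E(f)\ge3bk$ for every $E$ of class II. By (2), this proves (5) for class II.

## 8. Bounded order: class III

The number $m=q_0!$ is now fixed, and constants $C$ may depend on it.

Let $\mathcal S$ consist of the $\Gamma$-translates of the fixed loci of class III monodromies. For each $S\in\mathcal S$ choose a conjugate $\gamma_S$ of such a monodromy with fixed locus $S$. Nonzero angles are at least $1/m$. So it suffices to verify the hypotheses of Proposition 9 with $\beta=3bm$.

### 8.1 Matrices close to the identity in rank

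The element $\gamma=\gamma_S$ has age less than 1, so $S$ has codimension $c<m$. Being $F$-linear, $\gamma$ acts nontrivially on every factor. Hence $s<m$, and $h\to\infty$ as $n\to\infty$. We may therefore assume that the factors are classical of large dimension. Consider the action of $\gamma$ on the tangent space of one factor.

* *Symmetric or alternating matrices*, $z\mapsto AzA^t$. Let $x_i$ be the eigenvalues of $A$. There are three indices $i$ with $x_ix_j=1$ for all $j\ne i$. Thus $A=\pm1$ and $\gamma$ acts trivially, a contradiction.
* *Matrices of size $p\times q$*, with $p\le q$ and $p+q=h$. A map involving transposition has trace of absolute value at most $p$, and cannot occur. So $z\mapsto A_1zA_2^{-1}$. As $q>m$, some eigenvalue of $A_2$ equals every eigenvalue of $A_1$. After scaling, $A_1=1$ and $p\operatorname{rank}(A_2-1)<m$.
* *Type IV*, $z\mapsto e^{i\vartheta}Az$ with $A$ real orthogonal. The eigenvalue $e^{-i\vartheta}$ of $A$ has multiplicity more than half the dimension, so it is real. We may take $\vartheta=0$.

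Consequently $n<mh$, and each factor has real rank at most $m$. Fix a noncompact place $\sigma$. Then $\mathfrak g_F\otimes_\sigma\bar{\mathbb Q}$ is $\mathfrak{sl}(V)$ with $\dim V=h$, or $\mathfrak{so}(V)$ with $\dim V=h+2$.

Each $\gamma_S$ has a unique lift to $\mathrm{GL}(V)$, respectively $\mathrm O(V)$, with $\operatorname{rank}(\gamma_S-1)<m$. We use the same letter for the lift, which also satisfies $\gamma_S^m=1$. At any compact place all the lifts are unitary.

A word in at most three lifts fixes a subspace of codimension less than $3m$. Its eigenvalues on $V$ therefore also occur in the adjoint representation, where there are at most $C$ distinct eigenvalues. So they are algebraic units of degree at most $Cd$, and their conjugates are eigenvalues of the same word on $\mathfrak g_F$ at the various places.

**Lemma 11.** *Let $\Sigma$ be a set of these lifts. Suppose that $\gamma^{-1}\gamma'$ is never unipotent for distinct $\gamma,\gamma'\in\Sigma$. Suppose also that, for each fixed $\gamma$, these products have at most $R$ characteristic polynomials. Then*
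$$|\Sigma|\le\min\{(Ch)^{CR},(CR)^{Ch}\}.$$

*Proof.* Fix a transcendental number $t$, and put $P(g)=\sum_{j\le2m}t^j\operatorname{tr}\bigwedge^j(g-1)$. On the products in question, $P(g)=\det(1+t(g-1))$. This equals 1 only when $g$ is unipotent.

Let $P_\gamma(g)=\prod_a(P(\gamma^{-1}g)-a)$, where $a$ runs over the values $P(\gamma^{-1}\gamma')$ with $\gamma'\ne\gamma$. On $\Sigma$, the function $P_\gamma$ is nonzero exactly at $\gamma$. These functions are therefore linearly independent.

Write $g=1+A_1A_2^t$, where $A_1,A_2$ have $m$ columns. The $P_\gamma$ become polynomials of degree at most $4mR$ in $2m\dim V$ variables. Counting monomials gives both bounds. ∎

### 8.2 Fields of large degree

Suppose that $d\ge d_0$, with $d_0>m$ to be chosen. Then $X$ is compact. Take $S^\circ=S$ and $\lambda=e^{\epsilon d}$, with $\epsilon=\epsilon(m)$ small. Let $\Sigma$ be the set of $\gamma_S$ whose tubes contain a given point.

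We use Breuillard's height gap theorem [Br, Theorem 1.1]. It says that a finite subset of $\mathrm{GL}_k(\bar{\mathbb Q})$ of normalized height less than a constant $\epsilon_k>0$ generates a virtually solvable group. The normalized height is the usual weighted sum over places of $\log^+$ of the joint spectral radius. That radius is the exponential growth rate of the eigenvalues of words.

Three elements of $\Sigma$ preserve a subspace of dimension less than $3m$, and fix a complement by unitarity. By (8), they and their inverses have normalized height at most $(2m/d)\log(3\lambda)$. For small $\epsilon$ and large $d_0$, they therefore generate a virtually solvable subgroup of $\mathrm U(3m)$.

The identity component of its closure is a torus, so the closure is a limit of finite subgroups. By Jordan's theorem there is an integer $r=r(m)$ such that *all $r$-th powers in this group commute*.

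Fix $\gamma\in\Sigma$. Let $\mathfrak A$ be the group generated by all $\gamma^j\delta^r\gamma^{-j}$, where $\delta=\gamma^{-1}\gamma'$ and $\gamma'\in\Sigma$. It is commutative and diagonalizable. The element $\gamma$ permutes its weights on $V$, and moves fewer than $2m$ of them because $\operatorname{rank}(\gamma-1)<m$.

Let $z\ne1$ be an eigenvalue of $\delta^r$. Its eigenspace has dimension less than $2m$. If $\gamma$ preserves this eigenspace, so does $\gamma'$, and taking determinants shows that $z$ is a root of unity of bounded order. Otherwise $z=\chi(\delta^r)$ for a weight $\chi$ moved by $\gamma$.

Conjugation by $\operatorname{Gal}(\bar{\mathbb Q}/\sigma F)$ carries $V$ to $V$ or $V^*$, and respects the lifts by their uniqueness. It therefore permutes the moved weights and their inverses. So, for a moved weight $\chi$, all of $\chi(\mathfrak A)$ lies in one field $K$ with $[K:\sigma F]\le4m$.

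The units $\chi(\delta^r)$ have absolute value 1 at all embeddings of $K$ over compact places. At the remaining embeddings, of which there are at most $4m^2$, their logarithmic absolute values are bounded by $Cd$. Two such logarithmic vectors are equal or at distance at least $1/Cd$, by Dobrowolski's lower bound for Mahler measure [Do]. Also, $K$ contains at most $Cd^2$ roots of unity. So there are at most $d^C$ possibilities for $z$.

Lemma 11 now applies with $R\le d^C$, and gives $|\Sigma|\le d^{Ch}$. The right side of (9) is at least $(e^{\epsilon d}/45\beta)^{h/2}$. Thus (9) holds if $d_0$ is large. Fix such a $d_0$.

### 8.3 Fields of bounded degree

Suppose that $d<d_0$, and let $\lambda\le1$ be a small constant. If the tubes of $S$ and $S'$ meet, the eigenvalues of $\gamma_S^{-1}\gamma_{S'}$ are algebraic integers of bounded degree with bounded conjugates, by (8). They lie in a fixed finite set.

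**Lemma 12.** *For $\lambda=\lambda(m)$ small and $h$ large, there are sets $S^\circ$ as in Proposition 9 with the following property. If a point of the tube of $S$ with foot in $S^\circ$ lies in the tube of $S'\ne S$, then $\gamma_S^{-1}\gamma_{S'}$ is not unipotent.*

Given this, Lemma 11 applies with $R$ bounded, so $M$ is polynomial in $h$. The right side of (9) is at least $e^{-2\beta}(1+\lambda^2/9)^{h/2}$. Hence (9) holds for large $h$.

*Proof of Lemma 12.* If $X$ is compact, take $S^\circ=S$. Otherwise let $\Lambda\subset\mathfrak g$ be the group generated by the logarithms of unipotent elements of $\Gamma$. Since the real rank is bounded, these logarithms have bounded nilpotency index. Each is a polynomial with bounded denominators in its exponential, so $\Lambda$ is discrete.

A product of unipotent lifts to $V$ has integral eigenvalues, because a multiple of each weight lies in the root lattice. Thus $\operatorname{tr}_V(\xi\xi')$ has bounded denominator for $\xi,\xi'\in\Lambda$. The Killing form over $F$ is $2h\operatorname{tr}_V$ or $h\operatorname{tr}_V$. Hence, for some $C_1=C_1(m)$,
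$$B(\Lambda,\Lambda)\subset r_0^2\,\mathbb Z,\qquad r_0=\sqrt{h/C_1}.$$

Let $\mathfrak m$ be the $B$-orthogonal complement of $\mathfrak p'+[\mathfrak p',\mathfrak p']$. It depends only on $S$, contains $(\gamma_S-1)\mathfrak g$, and has $\mathfrak p$-part $\mathfrak n$. For $o\in S$ put
$$a(o)=\min\{|\xi|_o:0\ne\xi\in\Lambda\cap\mathfrak m\},\qquad S^\circ=\{a\ge r_0/4\}.$$

*The set $S^\circ$ has most of the volume.* The vectors of $\Lambda\cap\mathfrak m$ with $|\xi|_o<r_0$ span a $B$-isotropic space $A$. Thus $\dim A\le2c$, and $|\xi_{\mathfrak p}|^2=|\xi|_o^2/2$ on $A$.

Choose $v$ uniformly on the sphere of radius $\sqrt h/2$ in $\mathfrak p'$, and put $o'=\exp(v)o$. By (6), $\|2\operatorname{ad}v\|\le1$. Since $e^t\ge1+t+t^2/4$ on $[-1,1]$,
$$|\xi|_{o'}^2\ge|\xi|_o^2-2\langle[v,\xi],\xi\rangle_o+|[v,\xi_{\mathfrak p}]|_o^2.$$
The middle term has mean zero. For $\xi\in A$ and large $h$, (6) shows that the last term has mean at least
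$$\frac h{8n}\Big(\frac12-\frac{2c}h\Big)|\xi_{\mathfrak p}|^2\ge\frac{|\xi|_o^2}{64m}.$$

Write both terms as matrices in an orthonormal basis of $A$. Their entries are uniformly bounded linear or quadratic functions on the sphere, so they have variance $O(1/\dim\mathfrak p')$. As $\dim A$ is bounded, with probability $1-o(1)$ every nonzero vector of $A$ is longer at $o'$ than at $o$. Here $o(1)$ is uniform as $h\to\infty$.

All norms change by a factor less than 2. So if $a(o)<r_0/2$, then $a(o')>a(o)$ with probability $1-o(1)$.

Now choose $o$ at random in $\Gamma_1\backslash S$. By invariance of Liouville measure, $(o,o')$ and $(o',o)$ have the same law. If $a(o)<r_0/4$, then either $a(o')\le a(o)<r_0/2$ or $a(o)\le a(o')<r_0/2$. Each event has probability $o(1)$. Hence $S^\circ$ has at least half the volume for large $h$.

*There are no unipotent neighbours.* Let the foot $o$ lie in $S^\circ$, and suppose that $\delta=\gamma_S^{-1}\gamma_{S'}\neq1$ is unipotent. By (8), $\delta o=\exp(w)o$ with $|w|\le4\lambda\sqrt h$. For $\lambda\le1/8$, the Hilbert–Schmidt norm on $(\mathfrak g,|\cdot|_o)$ satisfies
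$$\|\delta-1\|_{HS}^2=\operatorname{tr}e^{2\operatorname{ad}w}-\dim\mathfrak g\le3|w|^2.$$
The nilpotency index is bounded, so $|\log\delta|_o\le C\lambda\sqrt h$.

For small $\lambda$, the vector $(\gamma_S-1)\log\delta\in\Lambda\cap\mathfrak m$ has norm less than $r_0/4$, and hence vanishes. So $\delta$ commutes with $\gamma_S$. Then $\gamma_{S'}=\gamma_S\delta$ has infinite order, a contradiction. ∎

This proves (5) for class III, and with it Theorem 2(a). There are only finitely many domains of dimension less than $n_0(b)$, so Corollary 5 gives Theorem 2(b). Theorem 1 follows. ∎

## 9. Two consequences

**Corollary 13.** *Up to isometry and scaling, there are only finitely many integral lattices $\Lambda$ of signature $(2,n)$, over all $n\ge3$, for which $\mathrm O^+(\Lambda)\backslash D_\Lambda$ is not of general type.*

*Proof.* By Theorem 1(b), only finitely many projective groups occur up to conjugacy. The group $\mathrm O^+(\Lambda)$ spans an order in $\operatorname{End}(\Lambda_{\mathbb Q})$, and so determines the rational quadratic space up to similarity. The lattices stable under that order form finitely many homothety classes. ∎

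**Corollary 14.** *Fix $b$. Only finitely many irreducible congruence pairs $(D,\Gamma)$ with $\dim D\ge2$ admit a nonzero modular form, of some weight $k>0$, whose divisor is at most $bk$ times the ramification divisor of $D\to X$.*

*Proof.* Let $f$ be such a form, and suppose that $(P_{2b})$ holds. Then $L-b\Delta^+$ is big. A branch divisor of index $r$ has coefficient $1-1/r$ in $\Delta$. So for some $j$ there are two linearly independent forms of weight $jk$ divisible by $f^j$. Dividing by $f^j$ gives a nonconstant holomorphic function on $X$. This is impossible, because $X^*$ is normal and $X^*\setminus X$ has codimension at least two. Now apply Theorem 2(b). ∎

For lattices of signature $(2,n)$ with $n\ge4$, Corollary 14 is due to Ma [Ma], who used it to prove a conjecture of Gritsenko and Nikulin in that range.
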